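\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{remark}{Remark}[section]
\newtheorem*{notation}{Notation}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\V}{\hat{\mathcal V}}
\newcommand{\nV}{\|\mathcal V\|_*}
\newcommand{\X}{\mathcal X}
\newcommand{\A}{\mathcal A}
\newcommand{\Er}{\mathcal E}
\newcommand{\bb}{\mathfrak b}
\newcommand{\e}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\jb}[1]{\langle #1\rangle}
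\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\para}[1]{\medskip\noindent{\bf$\bullet$ #1.} }
\newcommand{\step}[1]{\medskip\noindent{\bf\textit{Step} #1.}}

\title[The quantum Lenard--Balescu equation on the kinetic time scale]{Derivation of the quantum Lenard--Balescu equation\\ on the kinetic time scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a homogeneous gas of quantum particles with Boltzmann statistics, at density $\mu\to\infty$, with pair interaction $\mu^{-1}\mathcal V$. Its momentum distribution is expected to evolve on times of order $\mu$ according to the quantum Lenard--Balescu equation. We prove this on a time interval $[0,\mu T]$, for the full nonlinear equation with dynamical screening, in every dimension $d\geq2$ and for arbitrary Schwartz initial distributions. The potential is fixed, has mean zero, and is small in terms of $T$ and of the initial distribution.

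The proof gives a norm approximation of the many-body state. We truncate the logarithm of its Bargmann transform at order $\log\mu$, and we transport a cutoff along the associated probability current. All the errors then become Gaussian expectations, which are controlled by a single estimate on graphs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{General presentation}
Let $d\geq2$. We consider $N$ particles on the torus $\mathbb T_L=(\R/L\Z)^d$, at density $\mu=NL^{-d}$. Their momenta $p_j=-i\nabla_j$ take values in $\Z_L:=(2\pi L^{-1}\Z)^d$. The Hamiltonian on $L^2(\mathbb T_L)^{\otimes N}$ is
\[
H_N=\sum_{j=1}^N\frac{|p_j|^2}{2}+\frac1\mu\sum_{i<j}\mathcal V_L(x_i-x_j),\qquad
\mathcal V_L(x):=L^{-d}\sum_{k\in\Z_L}\V(k)e^{ik\cdot x},
\]
where $\V(k)=\int\mathcal V(x)e^{-ik\cdot x}\ud x$. We take $\hbar=1$; any other fixed value reduces to this one by scaling. Given a probability density $\Phi_0$ on $\R^d$, the state of the gas at time $t$ is
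\begin{equation}\label{eq:state}
F_N(t)=e^{-itH_N}F_0^{\otimes N}e^{itH_N},\qquad F_0:=\frac{\Phi_0(p)}{\tr\Phi_0(p)}.
\end{equation}
This is the model studied by Le Bihan in \cite{LB}.

\para{The effective equation on the kinetic time scale}
Since $F_0$ commutes with translations, it is a stationary solution of the Hartree equation. The momenta change only through the fluctuations of the mean field, and this takes a time $t=\mu\tau$ with $\tau$ of order one. Following Balescu \cite{Bal2}, the momentum distribution should then solve
\begin{gather}
\partial_\tau\Phi=Q(\Phi),\qquad\Phi(0)=\Phi_0,\tag{QLB}\label{QLB}\\
Q(\Phi)(v):=2\pi\iint\frac{\V(k)^2\,\delta\big(k\cdot(v_*-v-k)\big)}{|\e(\Phi,k,v)|^2}\big(\Phi(v+k)\Phi(v_*-k)-\Phi(v)\Phi(v_*)\big)\frac{\ud k\ud v_*}{(2\pi)^d},\nonumber\\
\e(\Phi,k,v):=1+\V(k)\int\frac{\Phi(v_*-k)-\Phi(v_*)}{k\cdot(v_*-v-k)+i0}\ud v_*.\nonumber
\end{gather}
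The dielectric function $\e$ describes the screening of each collision by the rest of the gas.\footnote{The formulas printed in \cite{LB} differ from these by a factor $\pi$ and by a sign in $\e$. The present ones come from the computation in Section~\ref{sec:ring}.}

In \cite{LB}, the time derivative of the momentum distribution is shown to be close to $\mu^{-1}Q(\Phi_0)$ on times $O((\log N)^{1-\delta})$, and the kinetic time is identified as the main open problem. On such short intervals the distribution does not move in the limit. The same paper develops the Cauchy theory of \eqref{QLB} and its semiclassical limit.

\para{The classical counterpart}
The classical equation is due to Lenard \cite{Len} and Balescu \cite{Bal1}, and its well-posedness is studied in \cite{DW}. Its derivation from Newton's equations is open. Duerinckx \cite{Due} proved consistency on logarithmic times. Duerinckx and Saint-Raymond \cite{DSR} reached a small power of $N$ in a linearized setting. The kinetic time has been reached for a tagged particle in two simplified models at equilibrium: a truncated hierarchy with added noise \cite{DLB}, and a background gas whose particles do not interact with each other \cite{BLB}. In both models the limit equation is linear and has no screening.

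\begin{notation}
We write $\jb\eta=(1+|\eta|^2)^{1/2}$ and $\check\Phi(\eta)=\int\Phi(v)e^{i\eta\cdot v}\ud v$. Let $\X$ be the Banach space of the functions $\Phi$ such that $\check\Phi$ is continuous and
\[
\|\Phi\|_\X:=\sup_\eta\jb\eta^{d+1}|\check\Phi(\eta)|<\infty .
\]
If $\Phi\in\X$ is a probability density, its image under $v\mapsto k\cdot v$ has a continuous density bounded by $C\|\Phi\|_\X/|k|$. This gives a meaning to the integrals above, and $Q(\Phi)\in L^1$ when $|\e|$ is bounded below.

Constants $C$ depend only on $d$, $\beta$ and $\Phi_0$ (see Theorem~\ref{thm}), unless stated otherwise. In a power $\mu^C$, the exponent depends only on $d$ and $\beta$. All estimates hold for $\mu$ large enough, the other parameters being fixed.
\end{notation}

\subsection{Statement of the result}

\begin{assumption}\label{ass}
The potential $\mathcal V$ is a real, even Schwartz function with $\int\mathcal V=0$. We set
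\[
\nV:=\sup_{k\neq0}\ \jb k^{d+2}\,\frac{|\V(k)|}{|k|}<\infty .
\]
\end{assumption}

\begin{theorem}\label{thm}
Fix $d\geq2$, $\beta\geq4$ and a Schwartz probability density $\Phi_0$. There exists $c_0>0$ such that the following holds for every $T\geq1$ and every $\mathcal V$ satisfying Assumption~\ref{ass} and $T\nV\leq c_0$.
\begin{itemize}
\item \emph{Kinetic equation.} Equation \eqref{QLB} has a unique solution $\Phi\in\mathcal C^1([0,T],\X)$ among the probability densities with $\|\Phi(\tau)\|_\X\leq2\|\Phi_0\|_\X$.
\item \emph{Validity on the kinetic time scale.} Let $\mu\to\infty$, with $N=\mu L^d$ and $\mu^{1+1/\beta}\leq L\leq\mu^\beta$. For every bounded continuous function $h$,
\begin{equation}\label{eq:main}
\sup_{\tau\in[0,T]}\ \tr\bigg[\Big|\frac1N\sum_{j=1}^Nh(p_j)-\int h(v)\Phi(\tau,v)\ud v\Big|^2F_N(\mu\tau)\bigg]\longrightarrow0 .
\end{equation}
\end{itemize}
\end{theorem}

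By exchangeability, \eqref{eq:main} implies propagation of chaos for the momenta: for every fixed $j$, the law of $(p_1,\dots,p_j)$ at time $\mu\tau$ converges weakly to $\Phi(\tau)^{\otimes j}$.

\begin{remark}
The potential does not depend on $\mu$. The limit $\Phi(\tau)$ therefore moves by an amount independent of $\mu$, and the screening is present to all orders in $\mathcal V$. The data need not be close to a Maxwellian, and no bound on the correlations at positive times is assumed.
\end{remark}

\begin{remark}
As in Lanford's theorem \cite{Lan}, the time interval is a small fixed fraction of the mean free time. We do not treat longer times, large potentials, or the classical system. The condition $\int\mathcal V=0$ is not imposed in \cite{LB}, and our proof needs it: a collision with momentum transfer $k$ lasts a time $1/|k|$, and we use that $\V(k)/|k|$ is bounded. The lower bound on $L$ says that a typical particle does not go around the torus before time $\mu T$.
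\end{remark}

\para{Ideas of the proof}
The remainder of a Duhamel expansion of the marginals involves a higher marginal, and the a priori bounds on it are useless when $t$ is of order $\mu$. We approximate the many-body state itself instead, so that unitarity controls the error without any Gronwall factor.

In Section~\ref{sec:reform} the state is written as a holomorphic function $\Psi_t(y)$ of a matrix $y$. We expand $\log\Psi_t$ in powers of the interaction and call $S_t$ its truncation at order $\log\mu$. The function $e^{S_t}$ has no reason to be square integrable, so it must be cut off. The main observation is that the generator of the dynamics is a combination of squares of real vector fields. Hence $|e^{S_t}|^2$ is transported, up to a small source, by a classical flow. If the cutoff is transported by the same flow, every error term becomes an expectation with respect to the \emph{initial} Gaussian measure (Section~\ref{sec:approx}).

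These expectations are sums over graphs with up to $O(\log^2\mu)$ edges, and we bound them in absolute value in Section~\ref{sec:diag}. The number of graphs grows factorially, but overlapping cycles cost negative powers of $\mu$, and this compensates. Only chains of rings survive in the limit. They are summed in Section~\ref{sec:coll}.

\medskip
Several ingredients are borrowed. The holomorphic representation is Bargmann's \cite{Bar}, and $e^{S}$ is a linked-cluster ansatz in the sense of \cite{CK}. The flow is of de Broglie--Bohm type \cite{Boh}; see \cite{VA} for currents of Husimi functions. Unitarity is used to bound remainders in \cite{EY}. Expanding to logarithmic order and inverting the linearized problem by its own expansion, with Gaussian hypercontractivity, is the scheme of Deng and Hani \cite{DH} for the wave kinetic equation. The passage from a coherent state to a fixed particle number is as in \cite{RS}. The summation of rings goes back to \cite{Bal1}, and we organize it by Rostoker's superposition principle \cite{Ros}.

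Nonlinear collisional equations have been derived on the kinetic time scale for dilute classical gases \cite{Lan,DHM} and for waves \cite{DH}. For weakly coupled quantum gases, term-by-term convergence is proved in \cite{BCEP}, and the decay of equilibrium time correlations in \cite{MNST}, following \cite{LS}. To our knowledge, Theorem~\ref{thm} is the first derivation of a nonlinear Lenard--Balescu equation, classical or quantum, on its own time scale.

\section{Reformulation of the dynamics}\label{sec:reform}

Throughout the paper, $0\leq t\leq\mu T$, and
\[
k_*:=\mu^{1/(2\beta)}\leq\mu^{1/8},\qquad M:=\lceil\log\mu\rceil .
\]

\subsection{Reduction to finite dimension}\label{sec:reduc}
Let $(e_p)_{p\in\Z_L}$ be the basis of plane waves. We work in the interaction picture, which does not affect functions of the momenta. In this picture $e^{ik\cdot x}$ becomes $W(k,tk)$, where
\begin{equation}\label{eq:weyl}
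W(k,\eta)e_p:=e^{i\eta\cdot(p+k/2)}e_{p+k},\qquad
W(k,\eta)W(k',\eta')=e^{\frac i2(\eta\cdot k'-\eta'\cdot k)}W(k+k',\eta+\eta').
\end{equation}
We make three modifications. Each one changes $F_N(t)$ in trace norm by less than any negative power of $\mu$.

First, we set $\V(k)=0$ for $|k|>k_*$. The change in $H_N$ has norm at most $N\sum_{|k|>k_*}|\V(k)|$.

Second, we multiply $\Phi_0$ by a smooth cutoff, equal to $1$ for $|p|\leq\mu/2$ and to $0$ for $|p|\geq\mu$. We call $F$ the resulting normalized one-particle density matrix.

Third, we replace $L^2(\mathbb T_L)$ by $\mathfrak h:=\operatorname{span}\{e_p:|p|_\infty\leq N^3\}$, and $e^{ik\cdot x}$ by the cyclic shift by $k$ of this box of momenta. On the range of $F^{\otimes N}$, the two Dyson series agree up to order $N^3/(2k_*)\geq N^{5/2}$. Their terms of order $n$ are bounded by $(CN^2)^n/n!$, so the tails are negligible. Note that $\dim\mathfrak h\leq\mu^C$.

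Let $E_k(t)$ be the cyclic shift in the interaction picture. It is unitary, $E_k(t)^*=E_{-k}(t)$, and these operators commute at equal times. In a product of at most $\mu$ of them applied to the range of $F$, the boundary of the box is not reached, so $E_k(t)$ acts as $W(k,tk)$. Moreover
\[
\tr\big(FW(k,\eta)\big)=\ind_{k=0}\,\check F(\eta),\qquad\check F(\eta):=\tr(Fe^{i\eta\cdot p}).
\]
By Poisson summation,
\begin{equation}\label{eq:Fcheck}
|\check F(\eta)|\leq C\jb\eta^{-d-1}\quad\text{for }|\eta|_\infty\leq L/2,\qquad\check F\to\check\Phi_0\quad\text{locally uniformly}.
\end{equation}

For any number $n$ of particles, let $U_n(t)$ be the propagator of
\begin{equation}\label{eq:Hint}
\frac\lambda{2N}\sum_k\V(k)\sum_{i,j=1}^nE_k(t)_i\,E_{-k}(t)_j .
\end{equation}
The terms $i=j$ add a constant. The parameter $\lambda$ is used to count orders, and the physical system is $\lambda=1$, $n=N$.

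\subsection{The Bargmann representation}
Let $\mathbb M$ be the space of matrices on $\mathfrak h$, with the Hilbert--Schmidt norm $|\cdot|$. Let $\gamma$ be the probability measure on $\mathbb M$ proportional to $e^{-|y|^2}\ud y$. We set $\varphi:=\sqrt{NF}$ and
\[
\Psi_t(y):=e^{-N/2}\sum_{n\geq0}\frac1{n!}\tr\big(y^{\otimes n}U_n(t)\varphi^{\otimes n}\big),\qquad\Psi_0(y)=e^{\tr(y\varphi)-N/2}.
\]
The measure $\P:=|\Psi_0|^2\gamma$ is the law of $\varphi+w$, where $w$ has independent standard complex Gaussian entries. We write $\E$ for its expectation, and $\|\cdot\|$, $\jb{\cdot,\cdot}$ for the norm and scalar product of $L^2(\gamma)$.

If the $B_n\in\mathbb M^{\otimes n}$ are symmetric tensors, then $\sum_n\frac1{n!}\tr(y^{\otimes n}B_n)$ has squared norm $\sum_n\frac1{n!}|B_n|^2$. For $A\in\mathbb M$, let $D_A$ be the holomorphic derivative in the direction $yA$. It corresponds to multiplying $B_n$ on the left by $\sum_jA_j$. Hence $\|\Psi_t\|=1$ and, for every polynomial $P$,
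\begin{equation}\label{eq:poisson}
\jb{\Psi_t,P(D_A)\Psi_t}=\sum_{n\geq0}e^{-N}\frac{N^n}{n!}\tr\Big[P\Big(\sum_{j\leq n}A_j\Big)U_n(t)F^{\otimes n}U_n(t)^*\Big].
\end{equation}
Also,
\begin{equation}\label{eq:schr}
i\partial_t\Psi_t=\lambda\mathsf H_t\Psi_t,\qquad\mathsf H_t=\frac1{2N}\sum_k\V(k)D_{E_k(t)}D_{E_{-k}(t)} .
\end{equation}

For Hermitian $A$, let $X_A$ be the real vector field $y\mapsto iyA$. Its flow is an isometry of $\mathbb M$, so $X_A$ is skew-symmetric in $L^2(\gamma)$. On holomorphic functions, $X_A=iD_A$. Let $A_\alpha$ run over the Hermitian matrices $\frac12(E_k+E_{-k})$ and $\frac1{2i}(E_k-E_{-k})$, and put $v_\alpha=\V(k)$ and $X_\alpha=X_{A_\alpha}$. As $\V$ is even,
\[
\mathsf H_t=-\frac1{2N}\sum_\alpha v_\alpha X_\alpha^2 .
\]
This formula extends $\mathsf H_t$ to a symmetric operator on smooth functions that need not be holomorphic.

\subsection{The truncated exponent and its flow}
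Write $\log\Psi_t=\sum_j\lambda^jS_{t,j}$ as a formal series. Each $S_{t,j}$ is a holomorphic polynomial in $y$. We set
\[
S_t:=\sum_{j\leq M}\lambda^jS_{t,j},\qquad\Er_t:=e^{-S_t}(i\partial_t-\lambda\mathsf H_t)e^{S_t}.
\]
By \eqref{eq:schr}, the terms of order at most $M$ cancel in $\Er_t$. With $D_k:=D_{E_k(t)}$, what remains is
\begin{equation}\label{eq:err}
\Er_t=-\frac\lambda{2N}\sum_k\V(k)\Big(\lambda^MD_kD_{-k}S_{t,M}+\sum_{\substack{i,j\leq M\\ i+j\geq M}}\lambda^{i+j}D_kS_{t,i}\,D_{-k}S_{t,j}\Big).
\end{equation}

We introduce the real vector field $\bb_t:=\frac\lambda N\sum_\alpha v_\alpha\Im(X_\alpha S_t)X_\alpha$. Explicitly,
\begin{equation}\label{eq:field}
\bb_t(y)=iy\,\Omega_t(y),\qquad\Omega_t:=\frac\lambda{2N}\sum_k\V(k)\big(D_kS_t+\overline{D_{-k}S_t}\big)E_{-k}(t).
\end{equation}
The matrix $\Omega_t$ is Hermitian, so $\bb_t$ is tangent to the spheres. It therefore generates a global flow $\Theta_{s,t}$ from time $s$ to time $t$.

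\begin{lemma}\label{lem:madelung}
The density $\varrho_t:=|e^{S_t}|^2$ satisfies
\begin{equation}\label{eq:cont}
\partial_t\varrho_t+\operatorname{div}_\gamma(\varrho_t\bb_t)=2\varrho_t\Im\Er_t .
\end{equation}
If $\chi_t$ is smooth and $(\partial_t+\bb_t\cdot\nabla)\chi_t=0$, then
\begin{equation}\label{eq:cut}
(i\partial_t-\lambda\mathsf H_t)(\chi e^S)=\chi\Er e^S+\frac\lambda{2N}\sum_\alpha v_\alpha\Big(X_\alpha(e^SX_\alpha\chi)+e^S\,\overline{X_\alpha S}\,X_\alpha\chi\Big).
\end{equation}
\end{lemma}

\begin{proof}
We have $\Er=i\partial_tS+\frac\lambda{2N}\sum v_\alpha(X_\alpha^2S+(X_\alpha S)^2)$. Since $\operatorname{div}_\gamma X_\alpha=0$, the imaginary part of this identity is \eqref{eq:cont}. Next,
\[
e^{-S}(i\partial_t-\lambda\mathsf H_t)(\chi e^S)=\chi\Er+i\partial_t\chi+\frac\lambda{2N}\sum_\alpha v_\alpha\big(X_\alpha^2\chi+2X_\alpha S\,X_\alpha\chi\big).
\]
The term $i\partial_t\chi$ cancels the contribution of $\Im X_\alpha S$, and we obtain \eqref{eq:cut}.
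\end{proof}

\section{{\it A priori} estimation of the diagrams}\label{sec:diag}

\subsection{Bound on the sum over graphs}
Let $I_n:=\{1,\dots,n\}\times\{+,-\}$ be the set of half-edges. Given momenta $k_e\in\Z_L$ and times $t_e$, the half-edge $a=(e,\pm)$ carries $k_a=\pm k_e$ and $t_a=t_e$. A partition $\pi$ of $I_n$ defines a graph with $n$ edges, whose vertices are the blocks of $\pi$. Loops and multiple edges are allowed. For a vertex $v$, put
\[
K_v:=\sum_{a\in v}k_a,\qquad Z_v:=\sum_{a\in v}t_ak_a .
\]
The weight of $\pi$ is
\[
w(\pi):=\sup_{(\kappa_v),(\zeta_v)}N^{|\pi|-n}\sum_{k_1,\dots,k_n}\int_{[0,\mu T]^n}\prod_e|\V(k_e)|\prod_v\ind\big\{K_v=\kappa_v,\ Z_v\in\zeta_v+[0,1)^d\big\}\ud t,
\]
where $\kappa_v,\zeta_v\in\R^d$. It is multiplicative over connected components.

\begin{prop}\label{prop:graph}
For $1\leq n\leq3M^2$,
\[
\frac1{n!}\sum_{\pi\ \mathrm{connected}}w(\pi)\leq N\,(CT\nV)^n .
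\]
\end{prop}

\begin{proof}
For each connected $\pi$, fix a root and a depth-first spanning tree. Let $n_0=|\pi|$. Each of the $\ell=n-n_0+1$ remaining edges, called \emph{chords}, joins a vertex (its \emph{foot}) to an ancestor or to itself (its \emph{head}). Changing signs, we assume that every edge carries $+k_e$ at its end farther from the root.

For $v$ different from the root, let $e(v)$ be the edge joining $v$ to its parent. Let $\mathcal C_v$ be the set of chords whose path in the tree contains $e(v)$.

\step{1} Integration over the tree. Summing the constraints over $v$ and its descendants gives
\begin{equation}\label{eq:cutid}
k_{e(v)}+\sum_{j\in\mathcal C_v}k_j=\kappa_v',\qquad
\Big|t_{e(v)}k_{e(v)}+\sum_{j\in\mathcal C_v}t_jk_j-\zeta'_v\Big|\leq\sqrt d\,(n+1),
\end{equation}
with constants $\kappa_v',\zeta_v'$. The first identity determines the momenta of the tree. The integrand vanishes unless the chord variables belong to each of the sets
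\[
\mathcal B_v:=\Big\{0<|k_{e(v)}|\leq k_*,\ \ \dist\Big(\sum_{j\in\mathcal C_v}t_jk_j-\zeta_v',\ \R k_{e(v)}\Big)\leq\sqrt d\,(n+1)\Big\}.
\]

We drop the constraint at the root and integrate the times $t_{e(v)}$, parents before children. The constraint at $v$ confines $t_{e(v)}$ to an interval of length $\sqrt d/|k_{e(v)}|$. Each tree edge thus contributes at most $\sqrt d\,\nV$.

For the chords we use $|\V(k)|\leq\nV\jb k^{-d-1}$ and $N^{n_0-n}=N(\mu L^d)^{-\ell}$. This yields
\begin{equation}\label{eq:wprob}
w(\pi)\leq N(CT\nV)^n\sup_{\kappa,\zeta}\operatorname{Prob}\Big(\bigcap_v\mathcal B_v\Big).
\end{equation}
Here the chord variables are independent, $t_j$ is uniform on $[0,\mu T]$, and $k_j\in\Z_L$ has law proportional to $\jb k^{-d-1}$.

\step{2} Gain from overlapping cycles. Suppose that $\mathcal C_v$ contains two chords $j\neq j'$, and condition on the variables of all the other chords. Then $k_{e(v)}=-(k_j+b)$, where $b-k_{j'}$ is fixed.

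Let $\delta=\mu^{-1/4}\geq1/L$. The $\delta$-neighbourhood of any affine hyperplane has probability at most $C\delta$. As $d\geq2$, outside an event of probability $C\delta$ we have $|b|\geq\delta$ and $\dist(k_j,\R b)\geq\delta$. On $\mathcal B_v$ this implies
\[
\dist(k_j,\R k_{e(v)})=\frac{|b|\dist(k_j,\R b)}{|k_{e(v)}|}\geq\frac{\delta^2}{k_*}.
\]
So $t_j$ is confined to an interval of length $Cnk_*\delta^{-2}$. The conditional probability of $\mathcal B_v$ is therefore at most
\[
C\delta+Cnk_*\delta^{-2}\mu^{-1}\leq\mu^{-1/5}.
\]

Let $x(\pi)$ be the maximal length of a sequence $v_1,v_2,\dots$ such that each $\mathcal C_{v_i}$ contains two chords outside $\mathcal C_{v_1}\cup\dots\cup\mathcal C_{v_{i-1}}$. The event $\mathcal B_v$ depends only on the chords in $\mathcal C_v$. Applying the previous bound successively, starting from the end of the sequence, we get
\begin{equation}\label{eq:gain}
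w(\pi)\leq N(CT\nV)^n\mu^{-x(\pi)/5}.
\end{equation}

\step{3} Structure of the graphs with $x(\pi)=x$. Let $a_v$ be the number of chords with foot $v$, and $c_v$ the number of children of $v$.

Run through the non-root vertices, children before parents. Select $v$ whenever $\mathcal C_v$ contains two chords that belong to no $\mathcal C_u$ with $u$ selected earlier; all the chords of $\mathcal C_v$ are then declared \emph{covered}. Let $U$ be the set of selected vertices, so that $|U|\leq x$. Just after $v$ has been treated, at most one chord of $\mathcal C_v$ is not yet covered. A chord first covered at $u$ therefore has its foot at $u$, or is the one left over by a child of $u$. We deduce:
\begin{enumerate}
\item[(a)] the paths of the uncovered chords are edge-disjoint;
\item[(b)] there are at most $s:=\sum_{u\in U}(a_u+c_u)\leq n$ covered chords.
\end{enumerate}

Now make a second run from scratch, with parents before children. It selects a set $U'$ with $|U'|\leq x$. A chord first covered at $u'\in U'$ has its head at the parent of $u'$, or is the one left over by this parent. A chord covered in the first run but not in the second belongs to some $\mathcal C_u$ with $u\in U$, and each $\mathcal C_u$ contains at most one such chord. Hence:
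\begin{enumerate}
\item[(c)] the heads of the chords covered in the first run lie in a set of at most $3x$ vertices.
\end{enumerate}

\step{4} Counting. Fix $n_0$ and $x$, and number the vertices in all $n_0!$ ways. There are at most $C^n$ choices for the numbers $(a_v)$ and $(c_v)$, the set $U$, the set of covered chords, and the set in (c). Once these are fixed, a numbered graph is determined by:
\begin{itemize}
\item the rooted tree (at most $n_0!/\prod c_v!$ choices);
\item the labels of the edges $e(v)$ ($n!/\ell!$ choices) and the orientations of all edges ($2^n$ choices);
\item the feet of the chords ($\ell!/\prod a_v!$ choices);
\item the lengths of the paths of the uncovered chords (at most $2^n$ choices, by (a));
\item the heads of the covered chords (at most $(3x)^s$ choices, by (b) and (c)).
\end{itemize}
The multinomial theorem gives $\prod_{u\in U}(a_u!c_u!)^{-1}\leq(2x)^s/s!$. Dividing by $n!\,n_0!$, and with $0^0=1$, we find
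\[
\frac1{n!}\#\{\pi:\ |\pi|=n_0,\ x(\pi)=x\}\leq C^n\max_{s\leq n}\frac{(6x^2)^s}{s!}.
\]
Finally $x^{2s}\mu^{-x/5}\leq(2s)!\,(5/\log\mu)^{2s}$ and $(2s)!/s!\leq(2s)^s$. Since $s\leq n\leq3M^2$,
\[
\frac{(6x^2)^s}{s!}\mu^{-x/5}\leq\Big(\frac{300\,s}{\log^2\mu}\Big)^s\leq C^n .
\]
We conclude by \eqref{eq:gain}, summing over $x\leq n$ and $n_0\leq n+1$.
\end{proof}

\subsection{Gaussian estimates}

\begin{definition}\label{def:diag}
A \emph{diagram} of order $n$ is a partition into blocks of the union of $I_n$ and of a set of at most four \emph{marks}, each block being declared holomorphic or antiholomorphic. To a block $B$ we associate, according to its type, the \emph{line}
\[
\mathcal L_B(y)=\tr(\mathsf a\,W_B\,\mathsf b)\qquad\text{or}\qquad\mathcal L_B(y)=\tr(\mathsf b^*W_B\,\mathsf a^*).
\]
In the absence of marks, $\mathsf a=y$, $\mathsf b=\varphi$, and $W_B$ is the product of the $E_{k_a}(t_a)$, $a\in B$, in some order. A mark in $B$ has one of two effects:
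\begin{itemize}
\item it inserts in $W_B$ a fixed operator, either $e^{i\eta\cdot p}$ or $E_k(t)$ with $|k|\leq k_*$;
\item it replaces $\mathsf a$ or $\mathsf b$ by a fixed matrix unit of the basis $(e_p)$.
\end{itemize}
A \emph{diagram sum} of order $n$ is a polynomial in $(y,\bar y)$ of the form
\begin{equation}\label{eq:dsum}
P(y)=\frac1{n!}\sum_{\mathfrak d}\sum_{k_1,\dots,k_n}\int_{[0,\mu T]^n}c_{\mathfrak d}(t_1,\dots,t_n)\prod_e\frac{\V(k_e)}N\prod_{B\in\mathfrak d}\mathcal L_B(y)\ud t_1\cdots\ud t_n .
\end{equation}
Here $|c_{\mathfrak d}|\leq1$, and $\mathfrak d$ runs over a family of diagrams with the same marks, in which each diagram is repeated at most $3^{n+1}$ times. Their graphs have at most two connected components. The order of the factors in $W_B$ may depend on $\mathfrak d$ and on the times.
\end{definition}

A diagram has at most $n+2$ lines, so $P$ has degree at most $n+2$.

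\begin{prop}\label{prop:gauss}
There is a constant $C_0$ such that, with $\theta:=C_0T\nV$, every diagram sum of order $n\leq\frac32M^2$ satisfies
\[
(\E|P|^2)^{1/2}\leq\mu^C\theta^n .
\]
If all its diagrams are connected and its only mark is an insertion $e^{i\eta\cdot p}$, then
\[
|\E P|\leq CN\theta^n,\qquad\E|P-\E P|^2\leq CN\theta^{2n}.
\]
\end{prop}

\begin{proof}
Write $|P|^2$ as a sum over pairs of diagrams, with half-edges in $I_{2n}$, and put $y=\varphi+w$. Each line is affine in $w$ or in $w^*$, and $\E[\tr(wA)\tr(Bw^*)]=\tr(BA)$. By Wick's formula, each line either stays alone, with $y$ replaced by $\varphi$, or merges with one line of the opposite type.

We obtain a partition $\pi$ of $I_{2n}$ whose graph has at most four components. The partition $\pi$, the position of the marks, and the types of the half-edges and marks determine the two diagrams and the pairing. So each $\pi$ occurs at most $C^{n+1}$ times. There may also be up to eight blocks made only of marks; each contributes at most $N$.

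Consider a vertex $v$ of $\pi$. Since $n\leq\frac32M^2$, we have $|Z_v|\leq CM^2k_*\mu T\ll L$. If $v$ involves no matrix unit, its value is $N\tr(FW)$, where $W$ is a product of the operators it carries. By \eqref{eq:weyl} and \eqref{eq:Fcheck}, its modulus is at most
\[
CN\,\ind\{K_v=\kappa\}\,\jb{Z_v-\zeta}^{-d-1}\leq CN\sum_{z\in\Z^d}\jb z^{-d-1}\ind\{K_v=\kappa,\ Z_v\in\zeta+z+[0,1)^d\},
\]
where $\kappa$ and $\zeta$ come from the insertions. The sum of the weights $\jb z^{-d-1}$ is finite.

If $v$ involves a matrix unit, its value is $\tr(\omega W)$, where $\omega$ has at most one nonzero entry, of modulus at most $N$. The operator $W$ is a shift times a diagonal unitary, so this value is bounded by $N\ind\{K_v=\kappa\}$ for some fixed $\kappa$. We cover the range of $Z_v$ by $CL^d$ unit cubes. There are at most eight such vertices.

Since $(n!)^{-2}\leq4^n/(2n)!$, we get
\[
\E|P|^2\leq\mu^C\,\frac{C^{n+1}}{(2n)!}\sum_\pi w(\pi).
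\]
The first claim follows by applying Proposition~\ref{prop:graph} to each component.

In the second case there is no matrix unit. The graphs contributing to $\E P$ are connected. Those contributing to the variance contain a merger between the two copies, so they are connected too. Proposition~\ref{prop:graph} then gives a single factor $N$. The case $n=0$ is immediate.
\end{proof}

\subsection{Expansion of the flow}
The Taylor coefficients of $\Theta_{s,t}$ at $\lambda=0$ are polynomials in $(y,\bar y)$. Let $Y_t$ and $\tilde Y_t$ be the Taylor polynomials of order $M$ of $\Theta_{0,t}$ and $\Theta_{t,0}$. We set
\[
J_t:=(\nabla\tilde Y_t)\circ Y_t,
\]
where $\nabla$ is the real differential in $y$.

Fix $\eta\in\R^d$, and let $h$ be $\cos(\eta\cdot p)$ or $\sin(\eta\cdot p)$. Let $\mathcal P_t$ be the following family of polynomials in $\lambda$:
\begin{itemize}
\item the entries of $Y_t$, $J_t$, $\partial_tY_t$ and $\partial_tJ_t$;
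\item $\lambda^j(D_hS_{t,j})\circ Y_t$, $\lambda^j(D_kS_{t,j})\circ Y_t$ and $\lambda^j(D_kD_{-k}S_{t,j})\circ Y_t$, for $j\leq M$ and $|k|\leq k_*$.
\end{itemize}
It has at most $\mu^C$ elements.

\begin{prop}\label{prop:flowexp}
Every $P=\sum_n\lambda^nP_n\in\mathcal P_t$ has degree at most $M^2+2M$ in $\lambda$. The coefficient $P_n$ has degree at most $n+2$ in $(y,\bar y)$, and
\[
(\E|P_n|^2)^{1/2}\leq\mu^C\theta^n .
\]
Moreover, the coefficients of $G:=(D_hS_t)\circ Y_t$ satisfy
\begin{equation}\label{eq:Gn}
|\E G_n|\leq CN\theta^n,\qquad\E|G_n-\E G_n|^2\leq CN\theta^{2n}.
\end{equation}
\end{prop}

\begin{proof}
We show that the coefficients are made of diagram sums, and then apply Proposition~\ref{prop:gauss}.

\step{1} The exponent. In the Dyson series of \eqref{eq:schr}, the term of order $n$ contains the time-ordered product of the $D_{E_{k_a}(t_a)}$, $a\in I_n$, applied to $\Psi_0$. Since $D_A\tr(yB\varphi)=\tr(yAB\varphi)$, this product equals
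\[
\Psi_0\sum_\pi\prod_{B\in\pi}\tr(yW_B\varphi),
\]
with each $W_B$ time-ordered. The amplitude factorizes over the connected components of $\pi$. By the exponential formula, for $n\geq1$, $S_{t,n}$ is the sum \eqref{eq:dsum} over the connected holomorphic diagrams, each taken once, with
\[
c_{\mathfrak d}=(-i/2)^n\prod_e\ind_{t_e\leq t}.
\]
Applying $D_A$ to $S_{t,n}$, $n\geq0$, adds the insertion $A$ to one of the lines.

\step{2} The flow. We have $\Theta_{s,t}(y)=y\,u_{s,t}(y)$, where, with oriented integrals,
\begin{equation}\label{eq:picard}
u_{s,t}(y)=\sum_{r\geq0}i^r\int_s^t\!\ud s_r\int_s^{s_r}\!\!\ud s_{r-1}\cdots\int_s^{s_2}\!\!\ud s_1\ \Omega_{s_1}(\Theta_{s,s_1}y)\cdots\Omega_{s_r}(\Theta_{s,s_r}y).
\end{equation}
By \eqref{eq:field}, each term of $\Omega_{s_j}$ is the product of $\lambda\V(k)/(2N)$, of the operator $E_{-k}(s_j)$, and of a connected diagram with the insertion $E_k(s_j)$. We call this diagram a \emph{cluster}; all its lines have the same type. We regard the two operators $E_{\pm k}(s_j)$ as the halves of a new edge, called a \emph{link}.

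In every line of the cluster, $y$ is replaced by $y\,u_{s,s_j}(y)$, and we expand again. For antiholomorphic lines we take the complex conjugate and change the signs of the momenta. Every link carries a factor $\lambda$, so the procedure stops at any given order.

An entry of $\Theta_{s,t}(y)$ is thus a sum over trees of clusters joined by links. The root cluster is a single line, in which $\mathsf b$ is a matrix unit. Each term is a connected diagram, and its number of edges is its order in $\lambda$.

It remains to label the edges. When sums of orders $n_1,\dots,n_r$ are multiplied, $\prod1/n_i!$ equals $1/n!$ times the number of ways to distribute $n=\sum n_i$ labels among the factors. In \eqref{eq:picard}, the order of the factors is dictated by the times of the links, so each unordered distribution of the labels contributes once. A labelled term is therefore determined by its diagram and its set of links: deleting the links gives back the clusters, and the root is recognized by its mark. So each diagram occurs at most $2^n$ times.

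The coefficient of a term is a product of factors $\pm1$, $\pm i$, $\frac12$ and of indicator functions. For $\Theta_{0,t}$ and $\Theta_{t,0}$, these express inequalities between the times of the edges, together with the conditions $t_e\leq t$.

\step{3} Composition with $Y_t$. Composing a diagram sum with $Y_t$ replaces $y$ by the truncation of $y\,u_{0,t}(y)$ in each line. This attaches trees of clusters as in Step 2, and the truncation only discards some terms. For the derivatives of $S_{t,j}$, a term is again determined by its diagram and its links.

For $J_t$, we first differentiate one line of $\tilde Y_t$ in a coordinate direction. This replaces its factor $\mathsf a$ by a matrix unit, up to a factor $\pm i$. A term is determined by its diagram and by two sets of links, those of $\tilde Y_t$ and those of $Y_t$. So each diagram occurs at most $3^n$ times.

In all cases the diagrams are connected and have at most two marks. The outer diagram has at most $M$ edges and $M+1$ lines, so the total order is at most $M+(M+1)M$. For $G_n$ we write $h$ as a combination of $e^{\pm i\eta\cdot p}$, and \eqref{eq:Gn} follows.

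\step{4} Time derivatives. In $Y_t$ and $J_t$, the variable $t$ appears only through the conditions $t_e\leq t$. Differentiation sets the time of one edge $e$ equal to $t$. For fixed $k_e$, this edge becomes a pair of insertions, and the remaining graph has at most two components. The derivative of a coefficient of order $n\geq1$ is thus an average over $e$ of expressions $\sum_kN^{-1}\V(k)P^{e,k}$, where $P^{e,k}$ is a diagram sum of order $n-1$. As $\sum_kN^{-1}|\V(k)|\leq\theta$, the bound follows.
\end{proof}

\section{Approximation of the many-body state up to the kinetic time}\label{sec:approx}

We fix a large integer $\nu$, depending only on $d$ and $\beta$. The exponents in the powers $\mu^C$ below \emph{do not depend on} $\nu$. We then take $c_0$ so small that
\begin{equation}\label{eq:small}
\theta\leq\frac{e^{-\nu}}{2\sqrt\nu}.
\end{equation}

\subsection{The set of good initial points}
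Let $m:=2M^2$. It bounds the degree in $(y,\bar y)$ of all the $P_n$. With Hilbert--Schmidt norms for the tensors $\nabla^jP_n$, we define
\[
\A_t(y):=1+\sum_{P\in\mathcal P_t}\sum_{n\geq0}\sum_{j\geq0}e^{2\nu n}(4m)^{-j}|\nabla^jP_n(y)|^2,\qquad\A:=\int_0^{\mu T}\A_t\ud t .
\]

\begin{lemma}\label{lem:A}
We have $|\nabla\A_t|\leq4\sqrt m\,\A_t$. There is $C_1=C_1(d,\beta)$ such that $\|\A_t\|_{L^\nu(\P)}\leq\mu^{C_1}$ and $\|\A\|_{L^\nu(\P)}\leq\mu^{C_1}$.
\end{lemma}

\begin{proof}
The first bound is the Cauchy--Schwarz inequality in the sum over $j$.

For the second we use two standard facts on a real polynomial $P$ of degree at most $q$ in Gaussian variables of variance $\frac12$. The Hermite expansion gives $\E|\nabla P|^2\leq2q\,\E|P|^2$. Hypercontractivity \cite[Theorem 5.10]{Jan} gives $\|P\|_{L^{2\nu}}\leq(2\nu-1)^{q/2}\|P\|_{L^2}$. By Minkowski's inequality and Proposition~\ref{prop:flowexp},
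\[
\|\A_t\|_{L^\nu(\P)}\leq1+\mu^C\sum_ne^{2\nu n}(2\nu)^{n+2}\theta^{2n}\sum_j2^{-j}.
\]
The series converge by \eqref{eq:small}.
\end{proof}

We set $A_*:=\mu^{C_1+1}$ and $\mathcal U:=\{\A<3A_*\}$. By Markov's inequality,
\begin{equation}\label{eq:bad}
\P(\A\geq A_*)\leq\mu^{-\nu}.
\end{equation}
Since $Y_t=y+O(\lambda)$, we have $\A\geq|y|^2$. Hence $|y|\leq\mu^C$ on $\mathcal U$.

\begin{prop}\label{prop:stab}
Let $\lambda=1$ and $y\in\mathcal U$. For all $t\leq\mu T$,
\[
\Theta_{0,t}(y)=Y_t(\xi_t)\quad\text{with}\quad|\xi_t-y|\leq\mu^{C-\nu},
\]
and
\[
|\nabla\Theta_{0,t}(y)^{-1}|\leq\mu^C,\qquad|\Er_t(\Theta_{0,t}y)|\leq\mu^{C-\nu}\A_t(y),\qquad|X_\alpha S_t(\Theta_{0,t}y)|\leq\mu^C\A_t(y)^{1/2}.
\]
\end{prop}

\begin{proof}
For a polynomial in $\lambda$, put $\tn P:=\sum_ne^{\nu n}|P_n|$. This norm is submultiplicative, and
\begin{equation}\label{eq:schwarz}
P=O(\lambda^{M+1})\quad\Longrightarrow\quad|P(\lambda=1)|\leq\mu^{-\nu}\tn P .
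\end{equation}

\step{1} Estimates near $y$. Let $\mathbb B$ be the ball of centre $y$ and radius $1/(4\sqrt m)$. By Lemma~\ref{lem:A}, $\A_t\leq e\,\A_t(y)$ on $\mathbb B$. Hence, on $\mathbb B$,
\begin{equation}\label{eq:monitor}
\tn{\nabla^jP}\leq\mu\,\A_t(y)^{1/2}\qquad(P\in\mathcal P_t,\ j\leq2).
\end{equation}
We apply this to $\partial_tY_t$ and $\partial_tJ_t$ and integrate in time, using $\A(y)\leq\mu^C$. This gives $\tn{\nabla^jY_t}+\tn{J_t}\leq\mu^C$ on $\mathbb B$, for $j\leq2$ and all $t$.

Since $\tilde Y_t\circ Y_t=\mathrm{id}+O(\lambda^{M+1})$, we have $J_t\nabla Y_t=\mathrm{Id}+O(\lambda^{M+1})$. By \eqref{eq:schwarz}, for $\nu$ large, $\nabla Y_t$ is invertible on $\mathbb B$ at $\lambda=1$, and $|(\nabla Y_t)^{-1}|\leq\mu^C$.

The residual $\delta_t:=\bb_t\circ Y_t-\partial_tY_t$ is the part of order larger than $M$ of $iY_t\,\Omega_t(Y_t)$. Likewise $\Er_t\circ Y_t=O(\lambda^{M+1})$. By \eqref{eq:field}, \eqref{eq:err}, \eqref{eq:schwarz} and \eqref{eq:monitor}, we have on $\mathbb B$, at $\lambda=1$,
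\[
|\delta_t|+|\nabla\delta_t|\leq\mu^{C-\nu}\A_t(y)^{1/2},\qquad|\Er_t\circ Y_t|\leq\mu^{C-\nu}\A_t(y).
\]

\step{2} Variation of constants. Consider the equation
\[
\dot\xi_t=\nabla Y_t(\xi_t)^{-1}\delta_t(\xi_t),\qquad\xi_0=y .
\]
On $\mathbb B$, the right-hand side and its differential are bounded by $\mu^{C-\nu}\A_t(y)^{1/2}$. The time integral of this bound is at most $\mu^{C-\nu}$. So the solution stays in $\mathbb B$ up to time $\mu T$, and
\[
|\xi_t-y|+|\nabla_y\xi_t-\mathrm{Id}|\leq\mu^{C-\nu}.
\]
By construction $\frac{\mathrm d}{\mathrm dt}Y_t(\xi_t)=\bb_t(Y_t(\xi_t))$, so $Y_t(\xi_t)=\Theta_{0,t}(y)$. The remaining claims follow from Step 1.
\end{proof}

\subsection{Norm approximation}
From now on $\lambda=1$, except in formal series. Let $\psi:\R_+\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We define
\[
\chi_0:=\psi(\A/A_*),\qquad\chi_t:=\chi_0\circ\Theta_{t,0},\qquad\Psi^{\rm app}_t:=\chi_te^{S_t}.
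\]
These functions are smooth and compactly supported, and $\chi_t$ is transported by $\bb_t$.

\begin{prop}\label{prop:norm}
For $\nu$ large enough, $\displaystyle\sup_{t\leq\mu T}\|\Psi_t-\Psi_t^{\rm app}\|\leq N^{-1}$.
\end{prop}

\begin{proof}
By \eqref{eq:cont} and Liouville's formula, the pull-back of $\varrho_t\gamma$ by $\Theta_{0,t}$ is
\[
\exp\Big(2\int_0^t\Im\Er_s\circ\Theta_{0,s}\ud s\Big)\,\P .
\]
On $\mathcal U$ the exponent is $O(\mu^{C-\nu})$, by Proposition~\ref{prop:stab}. So for every $g\geq0$,
\begin{equation}\label{eq:pull}
\int_{\Theta_{0,t}(\mathcal U)}g\,|e^{S_t}|^2\ud\gamma=\big(1+O(\mu^{C-\nu})\big)\,\E\big[\ind_{\mathcal U}\,g\circ\Theta_{0,t}\big].
\end{equation}
Together with \eqref{eq:bad} and Lemma~\ref{lem:A}, this gives
\[
\|\Psi^{\rm app}_t\|^2=1+O(\mu^{C-\nu}),\qquad\jb{\Psi_0,\Psi^{\rm app}_0}=1+O(\mu^{-\nu}),\qquad\|\chi_t\Er_te^{S_t}\|\leq\mu^{C-\nu}.
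\]

The gradient of $\chi_0$ is bounded by $C\sqrt m$ and vanishes on $\{\A<A_*\}$. The flow preserves $|y|$, and $|\nabla\Theta_{0,t}^{-1}|\leq\mu^C$ on the image of $\mathcal U$. Hence, for Hermitian $A$ of operator norm at most one,
\[
|X_A\chi_t|\circ\Theta_{0,t}\leq\mu^C\ind_{A_*\leq\A\leq2A_*}.
\]
By \eqref{eq:pull} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:layer}
\big\|(1+|X_\alpha S_t|)\,e^{S_t}X_A\chi_t\big\|^2\leq\mu^C\,\E\big[\ind_{\A\geq A_*}\A_t\big]\leq\mu^{C-\nu/2}.
\end{equation}

Since $\mathsf H_t$ is symmetric and $\Psi_t$ solves \eqref{eq:schr},
\[
i\frac{\mathrm d}{\mathrm dt}\jb{\Psi_t,\Psi^{\rm app}_t}=\jb{\Psi_t,(i\partial_t-\mathsf H_t)\Psi^{\rm app}_t}.
\]
We insert \eqref{eq:cut} and integrate by parts in the term $X_\alpha(e^SX_\alpha\chi)$. By \eqref{eq:poisson}, $\|X_\alpha\Psi_t\|\leq2N$. The right-hand side is therefore $O(\mu^{C-\nu/4})$.

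After integration in time, $\jb{\Psi_t,\Psi_t^{\rm app}}=1+O(\mu^{C-\nu/4})$. Hence $\|\Psi_t-\Psi_t^{\rm app}\|^2\leq\mu^{C-\nu/4}$, which is at most $N^{-2}$ for $\nu$ large.
\end{proof}

\subsection{Concentration of the momentum distribution}
Let $\mathfrak a_n(t,h)$ be the coefficient of $\lambda^n$ in $N^{-1}\jb{\Psi_t,D_h\Psi_t}$. It is real when $h$ is real.

\begin{prop}\label{prop:conc}
Let $h$ be $\cos(\eta\cdot p)$ or $\sin(\eta\cdot p)$. Then $|\mathfrak a_n(t,h)|\leq C\theta^n$ for $n\leq M$. With $\mathfrak a:=\sum_{n\leq M}\mathfrak a_n(t,h)$, we have, uniformly in $t\leq\mu T$,
\[
\tr\bigg[\Big(\frac1N\sum_{j=1}^Nh(p_j)-\mathfrak a\Big)^2F_N(t)\bigg]\leq CN^{-1/2}.
\]
\end{prop}

\begin{proof}
\step{1} The mean of $G=(D_hS_t)\circ Y_t$. In this step all identities are between formal series in $\lambda$. The coefficients of $\varrho_s/\varrho_0$ are polynomials, so we may integrate by parts.

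The function $g_s:=(D_hS_t)\circ\Theta_{s,t}$ solves $(\partial_s+\bb_s\cdot\nabla)g_s=0$. By \eqref{eq:cont}, $\frac{\mathrm d}{\mathrm ds}\int g_s\varrho_s\ud\gamma=O(\lambda^{M+1})$. Hence, modulo $\lambda^{M+1}$,
\[
\E G=\int g_0\varrho_0\ud\gamma=\int(D_hS_t)|e^{S_t}|^2\ud\gamma=\jb{\Psi_t,D_h\Psi_t}.
\]
So $\E G_n=N\mathfrak a_n$ for $n\leq M$. By \eqref{eq:Gn} and \eqref{eq:small}, $|\mathfrak a_n|\leq C\theta^n$ and, at $\lambda=1$,
\begin{equation}\label{eq:varG}
\E|N^{-1}G-\mathfrak a|^2\leq CN^{-1}+C\mu^{-2\nu}\leq CN^{-1}.
\end{equation}

\step{2} The Poisson ensemble. The operator $\mathcal O:=-iN^{-1}X_h-\mathfrak a$ is symmetric, and
\[
\mathcal O\Psi_t^{\rm app}=\chi_t(N^{-1}D_hS_t-\mathfrak a)e^{S_t}-iN^{-1}e^{S_t}X_h\chi_t .
\]
On $\mathcal U$, Proposition~\ref{prop:stab} and \eqref{eq:monitor} give
\[
|(D_hS_t)(\Theta_{0,t}y)-G(y)|=|G(\xi_t)-G(y)|\leq\mu^{C-\nu}\A_t(y)^{1/2}.
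\]
By \eqref{eq:pull}, \eqref{eq:layer} and \eqref{eq:varG}, we deduce $\|\mathcal O\Psi^{\rm app}_t\|^2\leq CN^{-1}$ for $\nu$ large.

By \eqref{eq:poisson}, $\|\mathcal O^2\Psi_t\|\leq C$. Proposition~\ref{prop:norm} now yields
\[
\|\mathcal O\Psi_t\|^2=\jb{\mathcal O^2\Psi_t,\Psi_t-\Psi_t^{\rm app}}+\jb{\mathcal O\Psi_t,\mathcal O\Psi_t^{\rm app}}\leq CN^{-1}+CN^{-1/2}\|\mathcal O\Psi_t\|.
\]
Therefore $\|\mathcal O\Psi_t\|^2\leq CN^{-1}$.

\step{3} Fixed number of particles. Formula \eqref{eq:poisson} expresses $\|\mathcal O\Psi_t\|^2$ as a sum of nonnegative terms. We keep the term $n=N$, whose weight $e^{-N}N^N/N!$ is at least $(3\sqrt N)^{-1}$. Finally we undo the reductions of Section~\ref{sec:reduc}.
\end{proof}

\section{Computation of the collision term}\label{sec:coll}

It remains to find the limit of $\mathfrak a_n$ for each fixed $n$. By linearity we take $h=e^{i\eta\cdot p}$.

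\subsection{The ring operators}
We expand the Heisenberg evolution of $h$ into nested commutators with \eqref{eq:Hint}. A \emph{history} of length $n$ is a sequence of $n$ pairs of distinct particles, in which each pair contains the particle $0$ or a particle of an earlier pair. New particles are numbered in order of appearance. A history defines a connected graph, with $\ell$ independent cycles.

The pair $e=\{i,j\}$, $i<j$, carries $k_e$ at $i$ and $-k_e$ at $j$. We define $K_v$ and $Z_v$ as in Section~\ref{sec:diag}, except that $\eta$ is now added to $Z_0$. The factorial moments of the Poisson law in \eqref{eq:poisson} are the powers of $N$. Using \eqref{eq:weyl}, we obtain
\begin{equation}\label{eq:dyson}
\mathfrak a_n(t,h)=\sum_{\rm histories}N^{-\ell}\sum_{k_1,\dots,k_n}\int_{t>t_1>\dots>t_n>0}\prod_e\V(k_e)s_e\prod_v\ind_{K_v=0}\,\check F(Z_v)\ud t_1\cdots\ud t_n,
\end{equation}
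where
\[
s_e:=2\sin\Big(\tfrac12k_e\cdot\big[(Z_i^e-t_eK_i^e)-(Z_j^e-t_eK_j^e)\big]\Big).
\]
Here $K^e_v$ and $Z^e_v$ are the values of $K_v$ and $Z_v$ computed with the edges $e'<e$ only.

A \emph{ring} is a history whose graph is a single cycle, of length $r\geq2$. It grows as an arc, from either end, so there are at most $2^r$ rings of length $r$. The constraints $K_v=0$ force one momentum $k=k_1$ to circulate around the cycle. The $s_e$ and $Z_v$ then depend only on differences of times. We define an $r$-linear operator $Q_r$ by its Fourier transform:
\[
\check Q_r(f_0,\dots,f_{r-1})(\eta):=\sum_{\rm rings}\int\frac{\ud k}{(2\pi)^d}\,\V(k)^r\int_{0=t_1>t_2>\dots>t_r}\prod_es_e\prod_v\check f_v(Z_v)\ud t_2\cdots\ud t_r .
\]
We write $Q_r(f)$ for $Q_r(f,\dots,f)$.

\begin{lemma}\label{lem:Qr}
We have $\|Q_r(f_0,\dots,f_{r-1})\|_\X\leq(C\nV)^r\prod_v\|f_v\|_\X$.
\end{lemma}

\begin{proof}
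Since $\sum_vZ_v=\eta$, some vertex $v_0$ satisfies $\jb\eta\leq r\jb{Z_{v_0}}$. We put the weight $\jb\eta^{d+1}$ on $\check f_{v_0}$. For each other vertex, $Z_v$ is a constant plus $k$ times the difference of the times of its two edges. These $r-1$ differences are coordinates with Jacobian one, and each integral is at most $C\|f_v\|_\X/|k|$. Finally $\int|\V(k)|^r|k|^{1-r}\ud k\leq C\nV^r$. Continuity in $\eta$ follows by dominated convergence.
\end{proof}

For $c_0$ small, the contraction principle then shows that
\begin{equation}\label{eq:series}
\partial_\tau\Phi^\lambda=\sum_{r\geq2}\lambda^rQ_r(\Phi^\lambda),\qquad\Phi^\lambda(0)=\Phi_0,
\end{equation}
has a unique solution on $[0,T]$ in the ball $\|\Phi^\lambda\|_\X\leq2\|\Phi_0\|_\X$. This solution is holomorphic for $|\lambda|<2$. We write $\Phi^\lambda=\sum_n\lambda^n\Phi^{(n)}$.

\subsection{The large density limit}

\begin{prop}\label{prop:limit}
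Fix $n$ and $\eta$. If $\tau_\mu\in[0,T]$ and $\tau_\mu\to\tau$, then
\[
\mathfrak a_n(\mu\tau_\mu,e^{i\eta\cdot p})\longrightarrow\check\Phi^{(n)}(\tau,\eta).
\]
\end{prop}

\begin{proof}
The sum \eqref{eq:dyson} is finite, and we treat each history separately. In this proof the constants may depend on $n$, $T$ and $\mathcal V$.

\step{1} Overlapping cycles. By \eqref{eq:Fcheck}, the contribution of a history with graph $\pi$ is at most $Cw(\pi)/N$. If some set $\mathcal C_v$ contains two chords, it tends to zero by \eqref{eq:gain}. If some $\mathcal C_v$ is empty, then $k_{e(v)}=0$ and the contribution vanishes.

In the remaining case, the graph is the edge-disjoint union of its $\ell$ fundamental cycles. Any cycle is a symmetric difference of these, so there is no other cycle. Each cycle $c$, of length $r_c$, carries a single momentum $k_c$.

\step{2} Duration of a cycle. Let $\mu\sigma_c$ be the latest time in the cycle $c$, and write its other times as $\mu\sigma_c+u_e$. The measure in \eqref{eq:dyson} becomes
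\[
\prod_c\Big(L^{-d}\sum_{k_c}\ud\sigma_c\Big)\ud u .
\]
The $Z_v$ depend only on $(k,u)$, and the integrand is bounded by
\[
C\prod_c|\V(k_c)|^{r_c}\prod_{v\neq0}\jb{Z_v}^{-d-1}.
\]

Removing the latest edge of each cycle leaves a spanning tree, which we root at $0$. As in Step 1 of Proposition~\ref{prop:graph}, the integral in $u$ of the last product is at most $C\prod_c|k_c|^{1-r_c}$. If we restrict it to $\max_{v\neq0}|Z_v|\geq R$, we gain a factor $C/R$. Summing the $Z_v$ over the vertices beyond an edge $e\in c$ gives $\pm u_ek_c$, so
\[
|u_e||k_c|\leq\sum_{v\neq0}|Z_v|.
\]
Therefore, up to an error $O(\delta)$ uniform in $\mu$, we may restrict to the compact set
\[
\delta\leq|k_c|\leq\delta^{-1},\qquad|u_e|\leq\delta^{-2}.
\]
The same holds when the sums over $k_c$ are replaced by integrals.

\step{3} Separation of the cycles. On this compact set, the cycles occupy disjoint subintervals of $[0,\mu\tau_\mu]$, except for a set of $(\sigma_c)$ of measure $O(\delta^{-2}\mu^{-1})$. So only the histories that list their cycles one after the other contribute to the limit.

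In such a history, each new cycle meets the previous ones at exactly one particle $v$, since otherwise there would be an extra cycle. All the $K$'s vanish when the new cycle starts. It is thus a ring through $v$, with the current value of $Z_v$ in the role of $\eta$. In particular the $s_e$ depend only on $(k,u)$. By \eqref{eq:Fcheck}, the Riemann sums converge as $\mu\to\infty$, and we then let $\delta\to0$.

The limit is a sum over sequences of rings of total length $n$, each attached to a particle already present. It is integrated over $\tau>\sigma_1>\dots>\sigma_\ell>0$ and evaluated on $\Phi_0$. This is the coefficient of $\lambda^n$ obtained by iterating, from a single factor $\check\Phi^\lambda(\tau,\eta)$, the following consequence of \eqref{eq:series}:
\[
\prod_v\check\Phi^\lambda(\tau,\eta_v)=\prod_v\check\Phi_0(\eta_v)+\sum_v\sum_r\lambda^r\int_0^\tau\check Q_r(\Phi^\lambda(\sigma))(\eta_v)\prod_{v'\neq v}\check\Phi^\lambda(\sigma,\eta_{v'})\ud\sigma .\qedhere
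\]
\end{proof}

\subsection{Summation of the rings}\label{sec:ring}

\begin{prop}\label{prop:ring}
Let $f$ be a probability density with $\|f\|_\X\leq2\|\Phi_0\|_\X$. For $c_0$ small, $|\e(f,k,v)-1|\leq\frac12$ and
\[
\sum_{r\geq2}Q_r(f)=Q(f).
\]
\end{prop}

\begin{proof}
We test against $h=\cos(\eta\cdot p)$ or $\sin(\eta\cdot p)$. Fix $k\neq0$. For any function $g$, set
\[
g^\sharp(p):=\tfrac12\big(g(p-\tfrac k2)+g(p+\tfrac k2)\big),\qquad g^\flat(p):=g(p-\tfrac k2)-g(p+\tfrac k2).
\]
We say that $A$ has symbol $a$ if $Ae_{p-k/2}=a(p)e_{p+k/2}$. Thus $E_k(s)$ has symbol $e^{isk\cdot p}$, and $i[E_k(0),h]$ has symbol $ih^\flat$. For a function $O$ of the momentum, write $\jb O:=\int Of$. If $A$ and $B^*$ have symbols $a$ and $b$, then
\[
\jb{[E_{-k}(s),A]}=\int e^{-isk\cdot p}f^\flat a\ud p,\qquad\tfrac12\jb{AB+BA}=\int f^\sharp a\bar b\ud p=:\Gamma(a,b).
\]

\step{1} Sum over the rings. After the first edge of a ring, the observable is $\V(k)A\otimes B$, where $A$ and $B^*$ have symbols $a_0=ih^\flat$ and $b_0=1$. Each further edge, except the last one, extends one end of the arc to a new particle. The old end takes part in no other commutator, so it can be averaged at once. An extension at time $s$ therefore replaces the symbol $a$ of that end by
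\[
\mathsf L_sa:=i\V(k)\,e^{isk\cdot p}\int e^{-isk\cdot p_*}f^\flat(p_*)a(p_*)\ud p_* .
\]
The same formula holds for $b$, by taking adjoints. Summing over all the extensions in $(s,0)$ produces the symbols $a_s$ and $b_s$ that solve
\[
-\partial_sa_s=\mathsf L_sa_s,\qquad-\partial_sb_s=\mathsf L_sb_s\qquad(s\leq0).
\]

The last edge joins the two ends. We use the identity
\[
[E\otimes E',A\otimes B]=\tfrac12[E,A]\otimes(E'B+BE')+\tfrac12(EA+AE)\otimes[E',B].
\]
It shows that closing the ring at time $s$ contributes
\[
\Gamma(\mathsf L_sa_s,b_s)+\Gamma(a_s,\mathsf L_sb_s)=-\partial_s\Gamma(a_s,b_s).
\]
All these sums converge absolutely, by the proof of Lemma~\ref{lem:Qr}. The contributions of $k$ and $-k$ are complex conjugates, and $\Gamma(a_0,b_0)$ is purely imaginary. Hence
\begin{equation}\label{eq:ringsum}
\int h\sum_rQ_r(f)=\int\V(k)\Re\Gamma(a_{-\infty},b_{-\infty})\frac{\ud k}{(2\pi)^d}.
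\end{equation}

\step{2} The dielectric function. For $g=1$ or $g=h^\flat$, define
\[
\kappa_g(u):=i\V(k)\int e^{iuk\cdot p}f^\flat g\ud p,\qquad R_g(\omega):=\int_0^\infty e^{-iu\omega}\kappa_g(u)\ud u .
\]
We have $\|\kappa_g\|_{L^1}\leq C\nV\|f\|_\X\leq\frac12$. The function $\e(\omega):=1-R_1(\omega)$ equals $\e(f,k,v)$ at $\omega=k\cdot(v+\frac k2)$. This proves the first claim. Since $g$ is real, Fourier inversion gives
\[
\Im R_g(\omega)=\pi\V(k)\int\delta(k\cdot p_*-\omega)f^\flat(p_*)g(p_*)\ud p_* .
\]

The solution of $-\partial_sg_s=\mathsf L_sg_s$ with $g_0=g$ is
\[
g_s(p)=g(p)+\int_0^{-s}z(u)e^{-iuk\cdot p}\ud u,\qquad z(u)=\kappa_g(u)+\int_0^u\kappa_1(u-u')z(u')\ud u' .
\]
This Volterra equation has a unique solution in $L^1(\R_+)$, with Fourier transform $R_g/\e$. So, with $R$ and $\e$ evaluated at $\omega=k\cdot p$,
\[
a_{-\infty}=i\big(h^\flat+R_{h^\flat}/\e\big),\qquad b_{-\infty}=1/\e .
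\]
It follows that $\Re(a_{-\infty}\overline{b_{-\infty}})=|\e|^{-2}(h^\flat\Im R_1-\Im R_{h^\flat})$.

\step{3} Conclusion. We insert this in \eqref{eq:ringsum} and exchange $p$ and $p_*$ in the term containing $R_{h^\flat}$. We obtain
\[
\pi\iiint\frac{\V(k)^2\,\delta(k\cdot(p-p_*))}{|\e(k\cdot p)|^2}\,h^\flat(p)\big(f^\sharp(p)f^\flat(p_*)-f^\flat(p)f^\sharp(p_*)\big)\frac{\ud k\ud p\ud p_*}{(2\pi)^d}.
\]
Put $v=p-\frac k2$ and $v_*=p_*+\frac k2$. Then $h^\flat(p)=h(v)-h(v+k)$, and the last bracket equals
\[
f(v+k)f(v_*-k)-f(v)f(v_*).
\]
The change of variables $(v,v_*,k)\mapsto(v+k,v_*-k,-k)$ conjugates $\e$ and changes the sign of this bracket. It turns the term $-h(v+k)$ into a second copy of the term $h(v)$. The integral is therefore $\int h\,Q(f)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm}}
Let $\Phi$ be the solution of \eqref{eq:series} with $\lambda=1$. Take a sequence $\tau_\mu\to\tau$ in $[0,T]$. By Proposition~\ref{prop:limit}, the bound $|\mathfrak a_n|\leq C\theta^n$ and dominated convergence,
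\[
\sum_{n\leq M}\mathfrak a_n(\mu\tau_\mu,e^{i\eta\cdot p})\longrightarrow\check\Phi(\tau,\eta).
\]
Proposition~\ref{prop:conc} then shows that, for every $\eta$, the variable $N^{-1}\sum_je^{i\eta\cdot p_j}$ converges in mean square to $\check\Phi(\tau,\eta)$ in the state $F_N(\mu\tau_\mu)$.

In particular $\check\Phi(\tau,\cdot)$ is a continuous limit of characteristic functions. By L\'evy's theorem, $\Phi(\tau)$ is a probability density, and the laws of $p_1$ are tight. By Proposition~\ref{prop:ring}, for probability densities in the ball $\|\cdot\|_\X\leq2\|\Phi_0\|_\X$, equation \eqref{QLB} is equivalent to \eqref{eq:series} with $\lambda=1$. This proves the first part of the theorem.

A bounded continuous function $h$ can be approximated uniformly on any cube by trigonometric polynomials bounded by $\|h\|_\infty+1$. By tightness, the convergence in mean square extends to $h$. Since the sequence $\tau_\mu$ is arbitrary and $\tau\mapsto\int h\,\Phi(\tau)$ is continuous, we obtain \eqref{eq:main}. \qed

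\end{document}
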